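# The polynomial threshold in the hypergraph Erdős–Gyárfás problem, and a dichotomy for colour patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all fixed $p>k\ge 2$, we colour the $k$-subsets of an $n$-set with $n^{o(1)}$ colours so that every $p$ vertices span at least $\binom{p-1}{k-1}$ colours. Demanding one more colour forces polynomially many, so this proves the polynomial-threshold conjecture of Conlon, Fox, Lee and Sudakov in every uniformity. More generally, we determine exactly which finite families of colour patterns can be avoided with $n^{o(1)}$ colours, and show that the form $\exp((\log n)^{1-\varepsilon})$ of our bound is best possible in this generality. As applications, we answer a question of Conlon, Fox, Lee and Sudakov on chromatic numbers of unions of colour classes, and prove Versteegen's conjecture on odd-Ramsey numbers.

## 1. Introduction

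Throughout, $n$ is large, all other parameters are fixed, and implied constants may depend on them.

### 1.1 Previous results

Let $f_k(n,p,q)$ be the least number of colours in an edge-colouring of the complete $k$-graph $K_n^{(k)}$ in which every $p$ vertices span at least $q$ colours. A central question is where this function becomes polynomial in $n$.

Erdős and Gyárfás [4] showed that $f_2(n,p,p)=n^{\Omega(1)}$ and asked about $f_2(n,p,p-1)$. Conlon, Fox, Lee and Sudakov [2] proved that it is $n^{o(1)}$.

For hypergraphs, the same authors [3] showed that $f_k(n,p,\binom{p-i}{k-i}+1)$ is at least a fixed positive power of the iterated logarithm $\log_{(i-1)}n$, where $\log_{(0)}n=n$. They conjectured that these thresholds are exact:
$$
f_k\left(n,p,\tbinom{p-i}{k-i}\right)=(\log_{(i-1)}n)^{o(1)}\qquad(0<i<k). \tag{1}
$$

The case $i=1$ is the polynomial-threshold conjecture; see also [6, Conjecture 1.15]. For $k\ge3$ it was known in the following cases:

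- $(k,p)=(3,4)$ and $(3,5)$, by Conlon, Fox, Lee and Sudakov [3]. The first of these answered a question of Graham, Rothschild and Spencer on Shelah's cube lemma.
- $p=k+1$, by Janzer and Janzer [6].

For $i\ge2$, Mubayi [7] proved (1) for $(k,p,i)=(3,5,2)$. This was extended to $(k,k+2,k-1)$ in [5].

### 1.2 New results

Our first theorem proves the polynomial-threshold conjecture in full.

**Theorem 1.** *For all $p>k\ge2$,*
$$
f_k\left(n,p,\tbinom{p-1}{k-1}\right)\le \exp\left(O\left((\log n)^{1-\frac1{p-1}}(\log\log n)^{\frac1{p-1}}\right)\right).
$$
*The colouring has the following stronger property. Every set $S$ with $k\le|S|\le p$ contains a pair such that each edge of $S$ through this pair has a colour appearing exactly once in $S$.*

For $k=2$, and in some small cases, better bounds on $f_k$ are known [2, 3]. For $k=2$, the stronger property gives every $K_p$ a colour that appears exactly once, as conjectured by Conlon and by Yip (see [10]).

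Our main result decides the polynomial versus subpolynomial question for every finite list of forbidden colour coincidences.

A *pattern* is a $k$-graph $H$ with at least one edge, together with a partition of its edges into *blocks*. A colouring of $K_n^{(k)}$ *contains* the pattern if some copy of $H$ has every block monochromatic. Different blocks are allowed to receive the same colour.

For a family $\mathcal F$ of patterns, let $f(n,\mathcal F)$ be the least number of colours in a colouring containing no member of $\mathcal F$, or $\infty$ if there is no such colouring. For example, $f_k(n,p,q)$ corresponds to all partitions of $K_p^{(k)}$ into fewer than $q$ blocks.

A *splitting* of a finite set $V$ is a sequence of partitions $\mathcal P=(P_1,\dots,P_{|V|})$, where $P_1=\{V\}$ and $P_{j+1}$ is obtained from $P_j$ by splitting one part into two nonempty parts. For $k$-sets $E,E'\subseteq V$, write $E\sim_{\mathcal P}E'$ if some $P_j$ has $k$ parts each of which meets both $E$ and $E'$.

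Let $j(E)$ be the first index at which the vertices of $E$ lie in distinct parts. Then $E\sim_{\mathcal P}E'$ if and only if $E$ and $E'$ meet the same parts of $P_{j(E)}$, and in that case $j(E)=j(E')$. Thus $\sim_{\mathcal P}$ is an equivalence relation. It has $\binom{j-2}{k-2}$ classes with $j(E)=j$, and hence $\binom{|V|-1}{k-1}$ classes in all.

A pattern is a *tree pattern* if its vertex set has a splitting $\mathcal P$ such that every block lies within a single class of $\sim_{\mathcal P}$. This is a finite, checkable condition.

**Theorem 2 (dichotomy).** *Let $k\ge2$ and let $\mathcal F$ be a finite family of $k$-uniform patterns.*

*(a) If $\mathcal F$ contains a tree pattern, then $f(n,\mathcal F)\ge n^{\Omega(1)}$.*

*(b) Otherwise $f(n,\mathcal F)\le\exp(O((\log n)^{1-\varepsilon}))$ for some $\varepsilon=\varepsilon(\mathcal F)>0$.*

Part (a) is a standard Cauchy–Schwarz argument. Part (b) says that this argument accounts for all polynomial lower bounds. It follows from a stronger statement about entire colour classes.

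**Theorem 3.** *For all $k\ge2$ and $m\ge1$ there are $\varepsilon>0$ and colourings of $K_n^{(k)}$ with $\exp(O((\log n)^{1-\varepsilon}))$ colours that have the following property. For any $m$ colours, there is a splitting $\mathcal P$ of the whole vertex set such that each of these $m$ colour classes lies within a single class of $\sim_{\mathcal P}$.*

We give two applications to graphs. The first answers a question raised in [2]; the case $m=2$ was proved in [3].

**Corollary 4.** *For every $m$, there is an edge-colouring of $K_n$ with $n^{o(1)}$ colours in which the union of any $m$ colour classes has chromatic number at most $m+1$.*

The value $m+1$ is best possible, because $f_2(n,m+1,m+1)\ge n^{\Omega(1)}$.

For the second application, let $H$ be a graph with a positive even number of edges. Its *odd-Ramsey number* $r_H(n)$ is the least number of colours in an edge-colouring of $K_n$ in which every copy of $H$ has some colour an odd number of times.

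Call $H$ *even-decomposable* if there is a chain $V(H)=V_0\supset\dots\supset V_l=\emptyset$ such that each $H[V_i]$ has an even number of edges and each $V_i\setminus V_{i+1}$ is independent. Versteegen [9] proved that $r_H(n)=n^{\Omega(1)}$ for such graphs and conjectured the converse. The case of cliques was recently settled in [11], after work on small cliques (see [10]). We prove the conjecture for all graphs.

**Corollary 5.** *If $H$ is not even-decomposable, then $r_H(n)=n^{o(1)}$.*

The maximum density of a linear $H$-graph code, in the sense of Alon, lies between $\Omega(r_H(n)^{-C})$ and $1/r_H(n)$ for a constant $C=C(H)$ [9, 10]. So this density is $n^{-o(1)}$ exactly when $H$ is not even-decomposable.

Finally, the bound in Theorem 2(b) has the right form, and $\varepsilon$ cannot be taken independent of $\mathcal F$.

**Theorem 6.** *Let $k\ge2$ and $j\ge1$. Let $\mathcal F$ consist of all $k$-uniform patterns on at most $6j+k-1$ vertices that are not tree patterns. Then*
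$$
f(n,\mathcal F)\ge\exp\left(\Omega\left((\log n)^{1-\frac1{j+1}}\right)\right).
$$

We do not settle (1) for $i\ge2$. In particular, Mubayi's bound on $f_3(n,p,p-2)$ is not extended here to $p\ge6$.

**Sources of ideas.** The grid construction of [3] stores extra information at the positions where two codewords agree. Our constructions iterate that idea over many scales. The relations $\sim_{\mathcal P}$ are familiar from partition calculus on $2^\omega$, where tuples are coloured by their shortest distinguishing prefixes; compare Shelah [8]. The use of powers of a digraph in Section 6 follows [1].

## 2. Proof of Theorem 1

Put $t=\lceil(\log n/\log\log n)^{1/(p-1)}\rceil$. For an integer $1\le x<n$, let $\ell(x)$ be the least prime not dividing $x$, and let $y(x)$ be the largest integer whose $t$-th power divides $x$. Define
$$
M(x)=y(x)\,\ell(x)^{t^{p-2}}.
$$
The product of the primes below $\ell(x)$ divides $x$, so Chebyshev's estimate gives $\ell(x)=O(\log n)$. Hence $M_0=\max_x M(x)$ satisfies
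$$
\log M_0\le\frac{\log n}{t}+O(t^{p-2}\log\log n)
=O\left((\log n)^{1-\frac1{p-1}}(\log\log n)^{\frac1{p-1}}\right).
$$

**Lemma 7.** *Every $S\subseteq[n]$ with $2\le|S|\le p$ contains distinct $a,b$ such that the elements of $S$ are pairwise incongruent modulo $M(|a-b|)$.*

*Proof.* Suppose not. Starting from any pair, we can choose pairs $e_1,\dots,e_p$ in $S$ whose positive differences $x_1,\dots,x_p$ satisfy $M(x_i)\mid x_{i+1}$ for $i<p$.

Put $\ell_i=\ell(x_i)$. Then $\ell_i^{t^{p-2}}\mid x_{i+1}$. Moreover, if $\ell_i^{t^s}\mid x_j$ with $s\ge1$ and $j<p$, then $\ell_i^{t^{s-1}}$ divides $y(x_j)$, and hence divides $x_{j+1}$. It follows that
$$
\ell_i\mid x_j\quad\text{for } i<j\le p,\qquad\text{whereas}\qquad \ell_i\nmid x_i.
$$
Therefore no path made of edges $e_j$ with $j>i$ joins the ends of $e_i$.

Now add $e_p,e_{p-1},\dots,e_1$ in turn to the empty graph on $S$. Each of these $p$ additions reduces the number of components. This is impossible, since $|S|\le p$. ∎

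Colour each $k$-set $E\subseteq[n]$ by
$$
\chi(E)=\big\{(M,\ E\bmod M): M=M(|a-b|)\text{ for some distinct }a,b\in E\big\},
$$
where $E\bmod M$ is the set of residues of the elements of $E$. This uses at most $M_0^{(k+1)\binom k2}$ colours.

Let $k\le|S|\le p$. Take $a,b$ from Lemma 7 and put $M=M(|a-b|)$. Suppose that $E,E'\subseteq S$ have the same colour and $a,b\in E$. Then $E\bmod M=E'\bmod M$, so $E=E'$. This proves the stronger property in the theorem.

In particular, deleting $a$ from $S$ destroys at least $\binom{|S|-2}{k-2}$ colours. Repeating the deletion shows that every $p$-set spans at least
$$
\sum_{s=k}^p\binom{s-2}{k-2}=\binom{p-1}{k-1}
$$
colours. ∎

## 3. A lemma on linear functionals

Lemma 7 finds one pair that can distinguish all the vertices of $S$. For Theorem 3 we need the opposite: one distinction that all of a given collection of pairs can make. The next lemma provides it.

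Put $a_s=(s+2)!/6$.

**Lemma 8.** *Let $s\ge1$, and let $t,L$ be powers of two with $t\ge3s$ and $L\ge t^{a_s}$. Let $\mathbb F$ be the field with $L$ elements and let $V=\mathbb F^L$. There are a set $\Phi$ of at most $L^s$ linear functionals on $V$ and, for each nonzero $x\in V$, a subset $W(x)\subseteq\Phi$ with $|W(x)|\le3L/t$, such that the following holds.*

*For every nonempty set $X$ of at most $s$ nonzero vectors, some functional*
$$
\phi\in\bigcap_{x\in X}\operatorname{span}W(x)
$$
*is nonzero on at least one element of $X$.*

*Proof.* We use induction on $s$. For $s=1$, let $\Phi$ consist of the coordinate functionals, and let $W(x)$ consist of one of them that is nonzero at $x$.

Let $s\ge2$. Since $(s+2)a_{s-1}=a_s$, we may apply the induction hypothesis on the same space $V$, with parameters $s-1$ and $t^{s+2}$. This gives $\Phi'$ and $W'$ with
$$
|\Phi'|\le L^{s-1},\qquad |W'(x)|\le 3L/t^{s+2}.
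$$

**Orders of vanishing.** Put $N=t^s$, which divides $L$. Identify $V$ with the space of polynomials in $z$ of degree less than $N$ with coefficients in $\mathbb F^{L/N}$. Fix $A\subseteq\mathbb F$ with $|A|=N$. For $\alpha\in A$, expand
$$
x=\sum_{i<N}x_{\alpha,i}(z-\alpha)^i.
$$
For $x\ne0$, let $\nu_\alpha(x)$ be the least $i$ with $x_{\alpha,i}\ne0$.

A nonzero coordinate polynomial of $x$ has degree less than $N$ and is divisible by $\prod_{\alpha}(z-\alpha)^{\nu_\alpha(x)}$. Hence
$$
\sum_{\alpha\in A}\nu_\alpha(x)<N. \tag{2}
$$
In particular, we may fix $\alpha(x)\in A$ with $\nu_{\alpha(x)}(x)=0$.

For $0\le u\le N$, define a linear map $T_{\alpha,u}:V\to V$ by
$$
T_{\alpha,u}x=\sum_{i<u}x_{\alpha,i}(z-\alpha)^i.
$$
Let $J_{\alpha,u}$ be the set of $uL/N$ functionals giving the coordinates of $x_{\alpha,0},\dots,x_{\alpha,u-1}$. These sets increase with $u$, and for every functional $\psi$,
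$$
\psi\circ T_{\alpha,u}\in\operatorname{span}J_{\alpha,u}. \tag{3}
$$

**The construction.** Put $U=\{1,t,\dots,t^{s-1}\}$. Let $W(x)$ be the union of the three sets
$$
\begin{aligned}
W_1(x)&=J_{\alpha(x),\,N/t},\\
W_2(x)&=\bigcup_{\alpha\in A}J_{\alpha,\,\lfloor\nu_\alpha(x)/t\rfloor},\\
W_3(x)&=\{\psi\circ T_{\alpha,u}:\ \alpha\in A,\ u\in U,\ T_{\alpha,u}x\ne0,\ \psi\in W'(T_{\alpha,u}x)\}.
\end{aligned}
$$
We have $|W_1(x)|=L/t$, and $|W_2(x)|\le L/t$ by (2). Also
$$
|W_3(x)|\le Ns\cdot 3L/t^{s+2}=3sL/t^2\le L/t.
$$

Let $\Phi$ consist of all members of the sets $J_{\alpha,N}$, together with all $\psi\circ T_{\alpha,u}$ for $\psi\in\Phi'$, $\alpha\in A$ and $u\in U$. It contains every $W(x)$, and
$$
|\Phi|\le NL+NsL^{s-1}\le t^{s+1}L^{s-1}\le L^s.
$$

**Finding a common functional.** Given $X$, choose $x_0\in X$ and put $\alpha=\alpha(x_0)$. The $s$ intervals $[u,tu)$, for $u\in U$, are disjoint, and none contains $\nu_\alpha(x_0)=0$. Since $|X|\le s$, we can fix $u\in U$ such that
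$$
\nu_\alpha(x)\notin[u,tu)\quad\text{for all }x\in X.
$$
Let $X'=\{x\in X\setminus\{x_0\}:\nu_\alpha(x)<u\}$. Then
$$
J_{\alpha,u}\subseteq W(x)\quad\text{for all }x\in X\setminus X'. \tag{4}
$$
For $x=x_0$ this follows from $u\le N/t$ and the definition of $W_1$. For the other vectors it follows from $\nu_\alpha(x)\ge tu$ and the definition of $W_2$.

If $X'$ is empty, choose $\phi\in J_{\alpha,u}$ with $\phi(x_0)\ne0$. Such a $\phi$ exists because $\nu_\alpha(x_0)=0$, and it has the required property by (4).

Otherwise $T_{\alpha,u}X'$ is a nonempty set of at most $s-1$ nonzero vectors. By induction, some
$$
\psi\in\bigcap_{x\in X'}\operatorname{span}W'(T_{\alpha,u}x)
$$
is nonzero on one of them. Put $\phi=\psi\circ T_{\alpha,u}$, which is nonzero on an element of $X'$. For $x\in X'$, it lies in $\operatorname{span}W_3(x)$. For $x\in X\setminus X'$, it lies in $\operatorname{span}W(x)$ by (3) and (4). ∎

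## 4. The universal colouring and the dichotomy

### Proof of Theorem 3

**The colouring.** Put $s=m\binom k2$. Let $t$ be the least power of two for which $L=t^{a_s}$ satisfies $L^L\ge n$. Minimality gives $L\log L=O(\log n)$. Since $L^2\ge\log n$, we also have $t\ge(\log n)^\varepsilon$, where $\varepsilon=1/(2a_s)$. In particular $t\ge3s$ for large $n$.

Apply Lemma 8, and take any $n$ points of $\mathbb F^L$ as the vertex set. For $W\subseteq\Phi$, write $\pi_W(v)=(\phi(v))_{\phi\in W}$. Colour a $k$-set $E$ by
$$
\chi(E)=\big\{(W,\ \pi_W(E)):W=W(a-b)\text{ for some distinct }a,b\in E\big\}.
$$
Here $a-b=b-a$, since $\mathbb F$ has characteristic two.

There are at most $(L^s+1)^{3L/t}L^{3kL/t}$ possibilities for each pair $(W,\pi_W(E))$. So the number of colours is at most
$$
\exp(O(L\log L/t))\le\exp(O((\log n)^{1-\varepsilon})).
$$

**The splitting.** Given $m$ colours, choose a representative edge of each one that is used. Call a pair of vertices *marked* if it lies in a representative. There are at most $s$ marked pairs.

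Start from the trivial partition $P_1$. Given $P_j$, call a marked pair *alive* if it lies within one part of $P_j$. If some pair is alive, apply Lemma 8 to the differences of all alive pairs. We obtain a functional $\phi_j$ with two properties:

- $\phi_j\in\operatorname{span}W(a-b)$ for every alive pair $\{a,b\}$;
- $\phi_j(a_0)\ne\phi_j(b_0)$ for some alive pair $\{a_0,b_0\}$.

Form $P_{j+1}$ by splitting the part containing $a_0,b_0$ according to whether or not $\phi_j(v)=\phi_j(a_0)$. Once no pair is alive, complete the splitting $\mathcal P$ arbitrarily.

**Verification.** Let $E$ be a representative and put $j=j(E)$. Some pair $\{a,b\}\subseteq E$ lies within one part of $P_{j-1}$. It was alive at each of the steps $1,\dots,j-1$. Therefore $\phi_1,\dots,\phi_{j-1}$ are all defined and lie in the span of $W=W(a-b)$.

Two vertices in different parts of $P_j$ are distinguished by one of these functionals. Hence
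$$
\pi_W(v)=\pi_W(v')\quad\Longrightarrow\quad v,v'\text{ lie in the same part of }P_j.
$$
If $\chi(E')=\chi(E)$, then $\pi_W(E')=\pi_W(E)$. So $E'$ meets each of the $k$ parts of $P_j$ that $E$ meets, and $E'\sim_{\mathcal P}E$. ∎

### Proof of Theorem 2(b)

A splitting restricts to any nonempty subset: intersect its parts with the subset, then discard empty parts and repeated partitions. Equivalent $k$-sets in the subset remain equivalent.

Apply Theorem 3 with $m$ the largest number of blocks in a member of $\mathcal F$. A copy of a pattern with at most $m$ blocks uses at most $m$ colours. Restricting the corresponding splitting to this copy shows that the pattern is a tree pattern. So no member of $\mathcal F$ occurs. ∎

### Proof of Theorem 2(a)

Let $(P_1,\dots,P_p)$ be a splitting witnessing that some member of $\mathcal F$ is a tree pattern. Let $\chi$ be an $r$-colouring of $K_n^{(k)}$, and put $R=r^{\binom pk}$. It suffices to show that $\chi$ contains the pattern whenever $n\ge(2R)^{2^p}$.

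Regard $(P_1,\dots,P_j)$ as a splitting of the $j$-element set $P_j$. Call an injection $g:P_j\to[n]$ *good* if equivalent $k$-subsets of $P_j$ have images of equal colour. Let $G_j$ be the number of good injections. We show by induction that
$$
G_j\ge(2R)^{1-2^{j-1}}n^j. \tag{5}
$$
This holds for $j=1$, and for $j=p$ it gives a copy of the pattern.

Suppose that $B\in P_j$ splits into $B',B''$. Group the good injections on $P_j$ by their restriction to $P_j\setminus\{B\}$ and by the colours they give to all $k$-subsets of $P_j$. There are at most $Rn^{j-1}$ groups.

An ordered pair of distinct injections $g',g''$ in one group determines an injection $g$ on $P_{j+1}$. It agrees with both outside $B',B''$, and has $g(B')=g'(B)$ and $g(B'')=g''(B)$. Different ordered pairs give different injections.

This $g$ is good. Indeed, a $k$-set containing both $B'$ and $B''$ is equivalent only to itself. Every other $k$-set $F$ projects to a $k$-set $\bar F\subseteq P_j$ with $\chi(g(F))=\chi(g'(\bar F))$, and equivalent sets have equivalent projections.

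By (5) and the assumption on $n$, we have $G_j\ge2Rn^{j-1}$. Cauchy–Schwarz now gives
$$
G_{j+1}\ge\frac{G_j^2}{Rn^{j-1}}-G_j\ge\frac{G_j^2}{2Rn^{j-1}},
$$
which proves (5) for $j+1$. ∎

## 5. The applications

When $k=2$, there is one class of $\sim_{\mathcal P}$ for each split. It consists of all edges between the two parts created by that split.

### Proof of Corollary 4

By Theorem 3, it suffices to show that a graph whose edges meet $i$ classes of a splitting is $(i+1)$-colourable. We use induction on the number of vertices.

Let the first split have parts $A$ and $B$. Suppose that the edges inside them meet $i_A$ and $i_B$ classes, respectively. If no edge joins $A$ to $B$, then $\max(i_A,i_B)+1\le i+1$ colours suffice. Otherwise $i=i_A+i_B+1$, and $(i_A+1)+(i_B+1)=i+1$ colours suffice. ∎

### Proof of Corollary 5

We have $r_H(n)=f(n,\mathcal F)$, where $\mathcal F$ consists of all partitions of $E(H)$ into blocks of even size. If $\mathcal F$ contains a tree pattern, then $H$ has an *even splitting*: one in which each class contains an even number of edges of $H$. By Theorem 2(b), it suffices to show that every graph with an even splitting is even-decomposable.

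A graph is even-decomposable exactly when it can be emptied by repeatedly deleting an independent set whose degrees, in the current graph, have even sum. Each such deletion can be broken into *elementary moves* of two kinds:

- delete one vertex of even degree;
- delete two nonadjacent vertices of odd degree.

We use induction on $|V(H)|$, the case of one vertex being trivial. The last split separates two vertices $u,v$. Its class is $\{uv\}$, so $uv\notin E(H)$.

Form $H'$ by replacing $u,v$ with one vertex $w$ whose neighbourhood is $N(u)\triangle N(v)$. This preserves the parity of the number of edges across every earlier split. So $H'$ has an even splitting, and by induction it can be emptied by elementary moves.

We imitate these moves in $H$. While $w$ is present, every other vertex has the same degree parity in the two current graphs, and $\deg w\equiv\deg u+\deg v\pmod 2$. Thus the moves before the deletion of $w$ are valid in $H$.

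If $w$ is deleted alone, delete $\{u,v\}$ from $H$. Otherwise $w$ is deleted with a nonadjacent vertex $z$, and both have odd degree. There are two cases.

- If $z$ is adjacent to neither $u$ nor $v$, delete $\{u,v,z\}$. This set is independent and has even degree sum.
- Otherwise $z$ is adjacent to both. Exactly one of $u,v$ has even degree, say $u$. Delete $u$, then $z$, then $v$. Each has even degree when it is deleted.

After this the two graphs coincide, so the remaining moves empty $H$. ∎

## 6. Proof of Theorem 6

Let $\chi$ be a colouring of $K_n^{(k)}$, with a palette of size $r\ge2$, that contains no member of $\mathcal F$. Fix a set $Z$ of $k-2$ vertices, and let $V$ be the set of the other $n-k+2$ vertices. Colour the pairs of $V$ by $c(uv)=\chi(Z\cup\{u,v\})$.

Put $T=\lceil(\log_2(2r))^{1/j}\rceil$. We shall prove that
$$
|V|\le(r+1)r^T. \tag{6}
$$
This gives $\log n=O((\log r)^{1+1/j})$, which is the theorem. Suppose that (6) fails.

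**Step 1: local structure.** Let $S\subseteq V$ with $2\le|S|\le6j+1$. The colour classes of $\chi$ on $S\cup Z$ form a tree pattern. Fix a splitting witnessing this. For distinct $u,v\in S$, let $d(u,v)$ be the first index at which they lie in different parts.

Two pairs in $S$ with the same $c$-colour $\gamma$ meet the same two parts of some partition. So they have the same value of $d$, which we call $d(\gamma)$. They both join the two parts created in passing from $P_{d(\gamma)-1}$ to $P_{d(\gamma)}$. This has two consequences:

(i) If distinct $u,v$ are both incident with edges of colour $\gamma$ inside $S$, then $d(u,v)\ge d(\gamma)$.

(ii) If $u,u',v\in S$ are distinct and $c(uv)=c(u'v)$, then $d(u,u')>d(u,v)$.

**Step 2: a digraph on colours.** For a $T$-tuple $\boldsymbol\gamma$ of colours, let $V_{\boldsymbol\gamma}$ be the set of vertices of $V$ incident with every colour in the tuple. Call $a\in V_{\boldsymbol\gamma}$ *exceptional for $\boldsymbol\gamma$* if there are no distinct $a',b\in V_{\boldsymbol\gamma}\setminus\{a\}$ with $c(ab)=c(a'b)$.

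For any fixed $b\in V_{\boldsymbol\gamma}$, the exceptional vertices other than $b$ are joined to $b$ in distinct colours. So each tuple has at most $r+1$ exceptional vertices. Since (6) fails, we can fix a vertex $a$ that is exceptional for no tuple.

Let $\Gamma$ be the set of colours incident with $a$. Define a digraph on $\Gamma$, with loops allowed, as follows. Put $\gamma\to\gamma'$ if there are distinct $a',b\in V\setminus\{a\}$ such that
$$
c(aa')=\gamma',\qquad c(ab)=c(a'b),\qquad b\text{ is incident with colour }\gamma.
$$
By the choice of $a$, any $T$ elements of $\Gamma$, with repetition allowed, have a common out-neighbour.

**Step 3: a short closed walk.** By induction on $i$, from any at most $T^i$ elements of $\Gamma$ there are walks of length exactly $i$ to a common endpoint. Let $D$ be the digraph whose arcs are the walks of length $j$. Then any at most $T^j$ vertices of $D$ have a common out-neighbour.

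Suppose that $D$ has no loop and no directed $2$-cycle. Then every nonempty $Y\subseteq\Gamma$ has a vertex with fewer than $|Y|/2$ out-neighbours in $Y$. Start from $Y=\Gamma$, and repeatedly replace $Y$ by the out-neighbourhood in $Y$ of such a vertex. We reach the empty set after at most $\log_2(2r)\le T^j$ steps. The chosen vertices then have no common out-neighbour, a contradiction.

Hence the original digraph has a closed walk
$$
\gamma_0\to\gamma_1\to\dots\to\gamma_{2j}=\gamma_0.
$$

**Step 4: the contradiction.** For each $1\le i\le2j$, choose witnesses $a_i',b_i,z_i$ for the $i$-th arc, so that
$$
c(aa_i')=\gamma_i,\qquad c(ab_i)=c(a_i'b_i),\qquad c(b_iz_i)=\gamma_{i-1}.
$$
Let $S$ consist of $a$ and all these witnesses. Then $|S|\le6j+1$, so Step 1 applies.

Inside $S$, both $a$ and $b_i$ are incident with colour $\gamma_{i-1}$. By (ii) and (i),
$$
d(\gamma_i)=d(a,a_i')>d(a,b_i)\ge d(\gamma_{i-1})
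$$
for every $i$. This is impossible around a closed walk. So (6) holds. ∎
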